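\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\A{{\mathbb A}} \def\F{{\mathbb F}} \def\Z{{\mathbb Z}}
\def\C{{\mathbb C}} \def\WW{{\mathbb W}}
\def\fg{{\mathfrak g}} \def\fa{{\mathfrak a}} \def\fs{{\mathfrak s}}
\def\fm{{\mathfrak m}} \def\cX{{\mathcal X}} \def\cK{{\mathcal K}}
\def\cJ{{\mathcal J}} \def\e{\varepsilon}
\def\End{\operatorname{End}} \def\tr{\operatorname{tr}}
\def\ad{\operatorname{ad}} \def\rk{\operatorname{rk}}
\def\Spec{\operatorname{Spec}} \def\ord{\operatorname{ord}}

\begin{document}

\title{Trajectories over Finite Fields and Generic Newton Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the $\F_p$-points at which a trajectory of a polynomial vector
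field in characteristic $p$ meets a hypersurface. Outside an algebraic
part, governed by an invariant variety of small degree, we save a power
of $p$ over the Bezout bound.

We deduce a uniform estimate of Lang--Weil type for Newton strata. In any
smooth projective family over $\Z$, all but a proportion $O(q^{-\eta})$ of
the fibers over $\F_q$ have the generic Newton polygon. This holds for all
finite fields, including prime fields, with no assumption on the monodromy
or on the generic polygon.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Multiplicity estimates control the contact between an algebraic variety and
the leaves of a foliation. In characteristic zero, Binyamini
\cite{B1} bounds the order of contact between a hypersurface and the
trajectories of a vector field at all points simultaneously. The main use of
such estimates is arithmetic, and his later work \cite{B2} counts algebraic
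points on leaves in the spirit of the Pila--Wilkie theorem \cite{PW}. We
study two counting problems over finite fields.
\begin{enumerate}
\item[I.] Given a trajectory of a polynomial vector field in characteristic
$p$, estimate the number of $\F_p$-points at which it meets a hypersurface.
\item[II.] Given a smooth projective family over $\Z$, estimate the number of
fibers over $\F_q$ whose Newton polygon is not the generic one.
\end{enumerate}
The two problems have the same difficulty. Modulo $p$, a transcendental
trajectory is typically replaced by an algebraic curve of degree about $p$,
and a jumping locus of Newton polygons by a hypersurface of degree at least
about $p$. A hypersurface of that degree can contain every $\F_p$-point, so
the Bezout and Lang--Weil bounds give nothing. The problems are linked
because Frobenius matrices are horizontal for the Gauss--Manin connection.

Problem I has been treated for particular equations by Stepanov's method
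\cite{St}. Mit'kin \cite{Mi} and Heath-Brown \cite{HB} obtained $O(p^{2/3})$
roots for the truncated logarithm and exponential. Ghosh and Ward
\cite{GW1,GW2} handled further truncated series, including certain
hypergeometric ones, for which they obtained $O(p^{11/12})$. These papers are
the closest predecessors of ours. Each case there needs its own proof that
the auxiliary polynomial is not zero.

For problem II, the generic polygon itself is known in many cases, for
instance for curves \cite{Ko}, complete intersections \cite{Il} and abelian
covers of the line \cite{Bl}. Such results concern $\bar\F_p$-points. The
count over $\F_p$ is classical for elliptic curves, and \cite{GW2} treats
some Hasse invariants of hypergeometric families. Equidistribution theorems
for $\ell$-adic sheaves do not control divisibility by $p$ once the Weil
bound allows many multiples of $p$. We know of no earlier nontrivial bound
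for general families.

\subsection{Statement of the main results}

Let $k$ be an algebraically closed field of characteristic $p$. Let
$\xi=\sum\xi_i\,\partial/\partial x_i$ be a polynomial vector field on
$\A^n_k$ of degree at most $\delta$, with $\xi_1=1$. A \emph{trajectory} is
a tuple $z=(z_1,\dots,z_n)$ of rational functions on a smooth projective
irreducible curve $B$ such that, with $t:=z_1$,
\[
 dt\ne0,\qquad dz_i=\xi_i(z)\,dt .
\]
It has \emph{height at most $h$} if $z_1,\dots,z_n$ and $t^p$ have degree at
most $h$. Add a coordinate $y$ with $\xi y=0$, and put
\[
 \hat z:=(z,t^p):B\dashrightarrow\A^{n+1},\qquad \Delta:=\{y=x_1\}.
\]
Let $\Sigma$ be the set of $b\in B$ where $z$ is regular and $t(b)\in\F_p$.
Thus $\hat z(\Sigma)\subset\Delta$ and $\#\Sigma\le h$.

\begin{Thm}\label{thm:count}
Let $0<\e\le1$, $\eta:=\e(n+4)^{-n-2}$ and $p\ge p_0(n,\delta,\e)$. For every
trajectory of height at most $h$ there is an irreducible $\xi$-invariant
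variety $W\supset\hat z(B)$ of degree at most $p^\e$ such that the following
hold for every polynomial $P$ of degree at most $p^\eta$.
\begin{enumerate}
\item If $P\circ\hat z\equiv0$ then $P$ vanishes on $W$.
\item For all but $2(n+1)h\,p^{-\eta}$ of the points $b\in\Sigma$ with
$P(\hat z(b))=0$, the point $\hat z(b)$ lies on an irreducible component of
$W\cap\Delta$ on which $P$ vanishes identically.
\end{enumerate}
\end{Thm}

We call $W$ an \emph{envelope} of $z$. The components in (2) play the role of
the algebraic part in the Pila--Wilkie theorem, and cannot be omitted. For
example, $z=(t,t^p-t)$ is a trajectory of a constant field, and its second
coordinate vanishes on all of $\F_p$.

Now let $S$ be a smooth scheme of finite type and relative dimension $m$ over
$\Z$. Let $\cX\to S$ be smooth and projective, and fix a cohomological degree
$i$. A point $s\in S(\F_q)$ of characteristic $p$ is \emph{exceptional} if
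the Newton polygon of $H^i_{\rm cris}(\cX_s)$ differs from the generic
polygon on the component of $S_{\F_p}$ containing $s$.

\begin{Thm}\label{thm:newton}
There are constants $C,\eta>0$, depending only on the family, such that for
every prime power $q$ the number of exceptional points in $S(\F_q)$ is at
most $Cq^{m-\eta}$.
\end{Thm}

In particular, if $p$ is large and $S_{\F_p}$ is geometrically irreducible,
then the generic polygon is attained over $\F_p$. Together with
\cite{Ko,Il,Bl}, the theorem shows that as $q\to\infty$ in any manner, almost
all curves of genus $g$ and almost all hypersurfaces of given degree and
dimension over $\F_q$ are ordinary. Likewise, almost all members of a Hurwitz
family of abelian covers of the line are $\mu$-ordinary. Counting integer
points in residue classes gives the following averaged statement over
$\mathbb Q$.

\begin{Cor}
Let $S$ be open in $\A^m_\Z$ and let $Y\ge x$. On average over
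$a\in\Z^m\cap[1,Y]^m$, the number of primes $p\le x$ for which $a\bmod p$ is
an exceptional point of $S$ is $O(x^{1-\eta})$, for some $\eta>0$.
\end{Cor}

The exponent in Theorem~\ref{thm:newton} is very small, and we have not tried
to optimize it. The theorem says nothing about the reductions of one fixed
variety.

\subsection{Structure of this paper}

In \S\ref{sec:bg} we collect standard facts. In \S\ref{sec:env} we construct
the envelope and prove Theorem~\ref{thm:count}. In \S\ref{sec:app} we show
that envelopes of Gauss--Manin connections are invariant under a part of the
monodromy Lie algebra, and deduce Theorem~\ref{thm:newton}. In
\S\ref{sec:unif} we prove an auxiliary lemma which makes the constants
independent of $p$.

\section{Background}\label{sec:bg}

\subsection{Varieties of bounded degree}\label{sec:var}

Let $Y\subset\A^N$ be reduced, nonempty and of pure dimension $\kappa$. The
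polynomials of degree at most $L$ restrict to a space of functions on $Y$ of
dimension at least $\binom{L+\kappa}{\kappa}$ and at most
$\deg Y\cdot(L+1)^\kappa$; see \cite{Ch} for the upper bound.

If $W$ is irreducible of degree $d$, then the polynomials of degree at most
$d$ vanishing on $W$ generate its ideal at the generic point. This follows
from generic projections \cite{Mu}. Hence a derivation which sends these
polynomials into the ideal of $W$ preserves that ideal.

\subsection{Connections}\label{sec:conn}

Let $B$ be a smooth projective curve and $B^\circ$ an affine open subset on
which $t$ is an \'etale coordinate. A \emph{connection} will mean a vector
bundle on $B$ with a connection having logarithmic poles and nilpotent
residues along $B\setminus B^\circ$. We write $\nabla$ for the covariant
derivative along $d/dt$. By the residue theorem, a horizontal subbundle has
degree $0$ in characteristic zero, and degree divisible by $p$ in
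characteristic $p$.

In characteristic $p$, the \emph{$p$-curvature} $\psi:=\nabla^p$ is linear
over the function field. It kills horizontal sections, and acts on tensor
constructions through the Lie algebra action. The order of a nonzero
horizontal section at a point of $B^\circ$ is divisible by $p$, since
otherwise differentiation would lower it.

\subsection{Newton polygons}\label{sec:np}

The Newton polygon of an $F$-isocrystal on a smooth connected variety is
constant on a dense open set. Every other polygon lies on or above the
generic one and has the same endpoints \cite{Ka79,Cr}. By strict convexity,
\emph{a polygon is generic if and only if the sum of the squares of its
slopes has the generic value}, and otherwise this sum is smaller. For an
$F$-crystal, the non-generic locus is empty or of pure codimension one
\cite[Theorem~4.1]{dJO}.

The least slope of a $\sigma$-linear bijection $\Phi$ equals
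$\lim v(\Phi^j)/j$, where $v$ is the least valuation of a matrix entry. The
least slopes of the exterior powers determine the polygon.

\section{The envelope of a trajectory}\label{sec:env}

The proof combines Stepanov's auxiliary polynomial with a descending chain of
varieties, of the kind used in zero estimates such as \cite{MW}. We stop the
chain at a gap in the degrees of the relations. This makes the non-vanishing
of the auxiliary polynomial automatic.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $N=n+1$, $c=N+3$, $\theta=\lfloor p^\eta\rfloor$ and
$L_j=\theta^{c^j}$. We may assume that $\theta$ is large in terms of $n$ and
$\delta$.

Start with $W_0=\A^N$. Suppose that some polynomial of degree at most
$L_{j+1}$ vanishes on $\hat z(B)$ but not on $W_j$. Then let $W_{j+1}$ be a
component of its zero locus in $W_j$ which contains $\hat z(B)$. The process
stops at some $j\le N-1$. Put
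\[
 W=W_j,\quad d=\deg W,\quad \kappa=\dim W,\quad L=L_{j+1},\quad T=\theta L.
\]
The Bezout theorem and the choice of $\eta$ give
\begin{equation}\label{eq:sizes}
 d\le L_1\cdots L_j\le L^{2/c},\qquad \theta\le L^{1/c},\qquad
 T\le\theta^{c^{N+1}}\le p^\e\le p .
\end{equation}
By construction,
\begin{equation}\label{eq:gap}
 \deg Q\le L\ \text{ and }\ Q\circ\hat z\equiv0
 \quad\Longrightarrow\quad Q|_W=0 .
\end{equation}
This proves (1). For any polynomial $Q$ we have
\begin{equation}\label{eq:chain}
 d(Q\circ\hat z)=((\xi Q)\circ\hat z)\,dt .
\end{equation}
If $Q$ vanishes on $W$ and has degree at most $d$, then $\xi Q$ vanishes on
$\hat z(B)$ and has degree at most $d+\delta\le L$. So it vanishes on $W$. By
\S\ref{sec:var}, $W$ is invariant.

We turn to (2). Since $t^p\ne t$, the set $W\cap\Delta$ is empty or of pure
dimension $\kappa-1$, and has degree at most $d$. Take the components on
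which $P$ is not identically zero, intersect them with $\{P=0\}$, and call
the union $Y$. It suffices to count the $b\in\Sigma$ with $\hat z(b)\in Y$.
We may assume $Y\ne\emptyset$. Then $Y$ has pure dimension $\kappa-2$ and
degree at most $d\theta$.

We look for a polynomial $Q$ of degree at most $L$, not vanishing on $W$,
with
\[
 \xi^jQ|_Y=0\qquad(0\le j<T).
\]
By \S\ref{sec:var} and \eqref{eq:sizes}, the number of linear conditions is
at most
\[
 T\cdot d\theta\,(L+\delta T+1)^{\kappa-2}
 \le(\delta+2)^N d\,\theta^\kappa L^{\kappa-1}
 \le(\delta+2)^NL^{\kappa-1/c}.
\]
There is a space of polynomials of degree at most $L$, of dimension at least
$L^\kappa/N!$, which restricts injectively to $W$. Since $L^{1/c}\ge\theta$
is large, $Q$ exists.

By \eqref{eq:gap} the function $Q\circ\hat z$ is nonzero, and it has at most
$NLh$ poles. Let $b\in\Sigma$ with $\hat z(b)\in Y$. All the functions
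$(\xi^jQ)\circ\hat z$ with $j<T$ vanish at $b$. Since $T\le p$, descending
induction using \eqref{eq:chain} gives
$\ord_b(\xi^jQ)\circ\hat z\ge T-j$. Hence there are at most
$NLh/T=Nh/\theta\le2Nhp^{-\eta}$ such points.
\end{proof}

\section{Application to Newton polygons}\label{sec:app}

The main case is that of a smooth projective family $\cX\to U$ with $U$ a
nonempty open subset of $\A^m_\Z$. We restrict it to polynomial curves
$u:\A^1\to\A^m$ of degree at most $e$, where $e\ge1$ is fixed. These curves
are parametrized by $\A_\Z^{m(e+1)}$. A \emph{jump} of $u$ is an
$\bar\F_p$-point of $u^{-1}(U)$ where the Newton polygon of $u^*\cX$ is not
the generic polygon of $u^*\cX$.

\begin{Prop}\label{prop:curve}
There are a nonempty open set $\Lambda\subset\A_\Z^{m(e+1)}$, an integer
$\ell\ge0$ and constants $C,\eta>0$ with the following properties.
\begin{enumerate}
\item Every $u\in\Lambda(\bar\F_p)$ meets $U$ and has at most $Cp^\ell$
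jumps.
\item Every $u\in\Lambda(\F_p)$ has at most $Cp^{1-\eta}$ jumps in $\F_p$.
\end{enumerate}
\end{Prop}

The proof occupies \S\S\ref{sec:setup}--\ref{sec:jumps}. Throughout, $C$
denotes constants independent of $p$ and $u$. By shrinking $\Lambda$ we may
assume that $p$ exceeds any such constant.

\subsection{The data in characteristic zero}\label{sec:setup}

Let $K_0$ be the function field of the parameter space, and pull $\cX$ back
by the generic curve. Choose a finite Galois extension of $K_0(t)$, with
group $\Gamma$. It is the function field of a smooth projective curve $B$,
geometrically connected over its field of constants $K_1$. We take the
extension large enough for the following to hold.
\begin{enumerate}
\item[(a)] The family has a projective semistable model over an intermediate
curve \cite{KKMS}. Let $H$ be the pullback to $B$ of its $i$-th relative
logarithmic de Rham cohomology. This is a connection in the sense of
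\S\ref{sec:conn} \cite{Ste}.
\item[(b)] The algebraic monodromy group $G$ of $H$ is connected. It is then
semisimple \cite[4.2.9]{De2}.
\end{enumerate}
Horizontal subbundles of tensor constructions on $H$ correspond,
geometrically, to subrepresentations of $G$ \cite{De1}. In particular the Lie
algebra of $G$ defines a horizontal subbundle $\fg\subset\End H$, which is a
sum of simple ideals $\fg_j$. Since $G$ is reductive, $\fg$ is the
annihilator of all horizontal sections of a suitable tensor construction
$\mathcal T$ on $H$. Fix a basis $\mathsf t_1,\mathsf t_2,\dots$ of these
sections.
\begin{enumerate}
\item[(c)] The $\fg_j$, and decompositions of $H$ and of all
$\bigwedge^r\fg_j$ into geometrically irreducible connections, are defined
over $K_1$.
\end{enumerate}
Let $V_1,\dots,V_s$ represent the isomorphism classes of irreducible summands
of all the $\bigwedge^r\fg_j$, and put $\ell=\sum\rk V_\alpha$. Each
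$V_\alpha$ is either trivial of rank one, or is acted on by $\fg$ through a
single simple factor, and irreducibly. The same is true of $\gamma^*V_\alpha$
for $\gamma\in\Gamma$, because $\gamma^*H=H$ and $\gamma$ permutes the
$\fg_j$.

Choose a $\Gamma$-stable affine open $B^\circ\subset B$ which is finite
\'etale over an open subset of $u^{-1}(U)$. Choose it so that all these
bundles are free on $B^\circ$, and fix frames. We give $\gamma^*V_\alpha$ the
pulled back frame. Spread all the data out over a finite \'etale extension
$R\subset K_1$ of a ring $R_0$, where $\Lambda=\Spec R_0$ is a small open
subset of the parameter space. We keep the same letters for specializations
of the data. The next lemma is proved in \S\ref{sec:unif}.

\begin{Lem}\label{lem:unif}
After shrinking $\Lambda$, the following hold at every geometric point of
$\Spec R$.
\begin{enumerate}
\item $\fg$ is the annihilator in $\End H$ of the tensors
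$\mathsf t_1,\mathsf t_2,\dots$.
\item Subsheaves of $\fg$ and of $V_\alpha$ have degree at most $C$. A
horizontal subbundle of degree zero in $\fg$ is a sum of some of the $\fg_j$.
One in $V_\alpha$ is $0$ or $V_\alpha$.
\item Let $\fa$ be a sum of some of the $\fg_j$, and let $b\in B^\circ$. Let
$E_0,\dots,E_{\ell-1}$ be bundles of equal rank, each of the form
$\gamma^*V_\alpha$. Let $M_j$ be a nonzero square matrix whose columns are
vectors in the fiber of $E_j$ at $b$, and suppose that $M_j$ is invertible
whenever $\fa$ acts trivially on $E_j$. Then the product function
$(X_j)\mapsto X_0X_1\cdots X_{\ell-1}$ has an iterated derivative along
$\fa_b$, possibly of order zero, which is nonzero at $(M_j)$.
\end{enumerate}
\end{Lem}

From now on fix $u\in\Lambda(k)$, where $k=\bar\F_p$, and extend it to a
homomorphism $R\to k$ with kernel $\fm$. By Lemma~\ref{lem:unif}(1), the
$p$-curvature $\psi$ of $H$ is a rational section of $\fg$. Let $\fa$ be the
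sum of those $\fg_j$ in which $\psi$ has a nonzero component.

\subsection{The algebraic part for a linear equation}

We show that the components in Theorem~\ref{thm:count} are invariant under
$\fa$. Passing to the module generated by derivatives is the idea of
Shidlovskii's lemma \cite{Sh}. The smallest Lie algebra containing the
$p$-curvature was studied by Katz \cite{Ka82}.

\begin{Prop}\label{prop:generic}
Let $E$ be a fixed direct sum of bundles $\gamma^*V_\alpha$. Let $M$ be a
horizontal section of $E$ over $B^\circ_k$ whose coordinates have degree at
most $Cp$. Let $P$ be a polynomial of bounded degree in the fiber
coordinates. Consider the points $b\in B^\circ(k)$ with $t(b)\in\F_p$ and
$P(M(b))=0$. For all but $Cp^{1-\eta}$ of them, every iterated derivative of
$P$ along $\fa_b$ vanishes at $M(b)$. Here $\eta>0$ depends only on $E$.
\end{Prop}

\begin{proof}
Embed $B^\circ$ over $R$ in an affine space with coordinates $w$, where
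$w_1=t$. Let $v=(v_1,\dots,v_\rho)$ be the fiber coordinates of $E$. The
derivation $d/dt$ and the connection define a polynomial vector field $\xi$
in $(w,v)$, of bounded degree $\delta$. The pair $(w,M)$ is a trajectory of
height at most $Cp$. Apply Theorem~\ref{thm:count} with $\e=1/(4\rho+4)$, and
let $W$ be the envelope and $d\le p^\e$ its degree.

By part (1) of that theorem, $W\subset B^\circ\times\A^\rho\times\A^1$. It
dominates $B^\circ\times\A^1$. Otherwise its projection to the
$(t,y)$-plane would be the curve $y=t^p$, which has degree $p>d$.

\emph{Step 1: $\fa$ is tangent to $W$.} Let $\mathcal F=k(B)(y)$. The space
of polynomials in $v$ over $\mathcal F$ of degree at most $d$ has dimension
$r\le(d+1)^\rho$, and both $\xi$ and $\fg$ act on it. Let $J$ be the set of
polynomials in $(w,v,y)$ of degree at most $d$ vanishing on $W$. Let $\cJ$ be
the $\mathcal F$-span of $J,\xi J,\xi^2J,\dots$. This space is $\xi$-stable,
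and its elements vanish on $W$. The chain of spans stabilizes within $r$
steps, so $\cJ$ has a basis $Q_1,\dots,Q_a$ of polynomials of total degree at
most $d+r\delta$. Put
\[
 \fs=\{A\in\fg\otimes\mathcal F:\ A\cJ\subset\cJ\}.
\]
This subspace is horizontal, because $[\xi,A]=\nabla A$. It contains $\psi$,
because $\xi^p$ acts as $\psi$ does.

Regard $\fs$ as a subbundle of $\fg$ on the curve $B$ over
$\overline{k(y)}$. It is the kernel of the linear map
\[
 A\mapsto\big((AQ_j)\wedge Q_1\wedge\dots\wedge Q_a\big)_{j\le a}.
\]
The entries of this map are polynomials in $w$ of degree at most
\[
 (r+1)(d+r\delta)+C\le Cd^{2\rho+1}\le Cp^{1/2}.
\]
So $\fg/\fs$ has bounded rank and embeds in a sum of copies of a line bundle
of degree at most $Cp^{1/2}$. Therefore $-Cp^{1/2}\le\deg\fs\le C$. This
degree is divisible by $p$, so it is zero. By Lemma~\ref{lem:unif}(2), $\fs$
is a sum of simple factors. Since it contains $\psi$, it contains $\fa$.

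Thus every section $A$ of $\fa$ over $B^\circ$ maps $J$ into $\cJ$. By
\S\ref{sec:var} it preserves the ideal of $W$.

\emph{Step 2: $\fa$ is tangent to each component $Y$ of $W\cap\Delta$.} The
derivation $A$ kills $y-t$. So it acts on the local ring of the scheme
$W\cap\Delta$ at the generic point of $Y$. This ring has length at most
$d<p$. If $\phi$ lies in its maximal ideal, then $\phi^d=0$. Applying $A^d$
gives $d!\,(A\phi)^d\in(\phi)$, so $A\phi$ lies in the maximal ideal too.

Hence, if $P$ vanishes on $Y$, so do all its iterated derivatives along
$\fa$. Theorem~\ref{thm:count}(2) now gives the claim.
\end{proof}

\subsection{Frobenius matrices}

Let $\WW$ be the ring of Witt vectors of $R/\fm$. Lift $R\to R/\fm$ to an
injective homomorphism $R\to\WW$. This is possible because $R$ is smooth over
$\Z$ and $\WW$ has infinite transcendence degree.

We use the following facts from logarithmic crystalline cohomology
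\cite[Theorems~6.2 and~6.4]{Kato}, \cite[Proposition~2.24]{HK}. On $B_\WW$,
the bundle $H$ is a logarithmic crystal, and hence so are the direct summands
of its tensor constructions. Crystals have a Frobenius pullback $F^*$, which
is a tensor functor. It is computed locally by a lift of Frobenius, and its
reduction modulo $p$ is the usual pullback with the canonical connection.
There is a horizontal isomorphism
\[
 \Phi:F^*H[1/p]\to H[1/p],
\]
which induces the crystalline Frobenius of the fiber at each point of
$B^\circ(k)$. Since $B$ is projective, all these bundles and maps are
algebraic.

The sections $\Phi(F^*\mathsf t_j)$ are horizontal and independent, so they
form a basis of the horizontal sections of $\mathcal T[1/p]$. Hence $\Phi$
maps $F^*\fg$ onto $\fg$.

Suppose that $\Phi$ maps $F^*E$ onto a semisimple connection $E$. Comparing
lengths shows that $F^*$ takes the irreducible summands of $E$ to
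irreducibles, and so permutes their isomorphism classes. It follows that
$\Phi$ permutes the $\fg_j$, and that there is a permutation $\tau$ with
$F^*V_\alpha[1/p]\cong V_{\tau\alpha}[1/p]$. Scale these isomorphisms by
powers of $p$ to obtain horizontal maps
\[
 \varphi_\alpha:F^*V_\alpha\to V_{\tau\alpha}
\]
over $B_\WW$ which are nonzero modulo $p$. Let $M_\alpha$ be the matrix of
$\varphi_\alpha$ modulo $p$, with respect to the Frobenius pullback of the
frame of $V_\alpha$ and the frame of $V_{\tau\alpha}$. Write $M^{(p)}$ for
the entrywise $p$-th power of a matrix. The $j$-fold composite of the maps
$\varphi$, starting from $V_\alpha$, has modulo $p$ the matrix
\[
 \Pi_{\alpha,j}=M_{\tau^{j-1}\alpha}\,M_{\tau^{j-2}\alpha}^{(p)}\cdots
 M_\alpha^{(p^{j-1})}.
\]

\begin{Lem}\label{lem:frob}
\begin{enumerate}
\item The columns of $M_\alpha$ are horizontal, and its entries have degree
at most $Cp$. It vanishes at no more than $C$ points of $B^\circ$. The same
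is true of $\det M_\alpha$, unless this is identically zero.
\item $\Pi_{\alpha,j}\not\equiv0$ for all $j$.
\item If $V_{\tau\alpha}$ has zero $p$-curvature, then
$\det M_\alpha\not\equiv0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) A Frobenius pullback of a frame is horizontal modulo $p$, and has zeros
and poles of order at most $Cp$ at the boundary. Since $\varphi_\alpha$ is
horizontal and regular on $B$, the first sentence follows. The rest follows
because zeros of horizontal sections have order divisible by $p$.

(2) Work modulo $p$. Linear relations among horizontal vectors are defined
over the field of $p$-th powers. So $\ker\varphi_\alpha=F^*\cK$ for a
subbundle $\cK\ne V_\alpha$. As $F^*(V_\alpha/\cK)$ embeds in
$V_{\tau\alpha}$, we have $p\deg(V_\alpha/\cK)\le C$. Hence $\deg\cK\ge0$.

Put $\cK_0=\cK$, and let $\cK_{j+1}$ be the kernel of the linear map
$\cK_j\to(V_\alpha/\cK_j)\otimes\Omega^1(\log)$ induced by the connection.
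Subsheaves of $V_\alpha/\cK_j$ have degree at most $C-\deg\cK_j$, so
$\deg\cK_{j+1}\ge2\deg\cK_j-C$. The chain stops within $\rk V_\alpha$ steps,
at the largest horizontal subsheaf of $\cK$. Its degree is bounded and
divisible by $p$, hence zero. By Lemma~\ref{lem:unif}(2),
\begin{equation}\label{eq:K}
 \cK\text{ contains no nonzero horizontal subsheaf.}
\end{equation}
The image of any composite of the maps $\varphi$ is horizontal. By
\eqref{eq:K}, if this image is nonzero then the next map does not kill its
Frobenius pullback. This proves (2) by induction.

(3) We use the computation behind Katz's formula for the $p$-curvature
\cite{Ka72}. Work in the completed local ring of $B_\WW$ at the generic point
of the special fiber, with the lift of Frobenius given by $F(t)=t^p$. Let $v$
lift a rational section of $\cK$, so that $\varphi_\alpha(F^*v)=pw$ for some
$w$. Since $\varphi_\alpha$ is horizontal,
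\[
 \nabla w=t^{p-1}\varphi_\alpha(F^*\nabla v).
\]
Modulo $p$, the vector $\varphi_\alpha(F^*\nabla v)$ is horizontal. Applying
$\nabla^{p-1}$ therefore gives $\psi(w)=-\varphi_\alpha(F^*\nabla v)$. If the
$p$-curvature vanishes, this shows that $\cK$ is horizontal. Then $\cK=0$ by
\eqref{eq:K}.
\end{proof}

Call $b\in B^\circ(k)$ \emph{good} if $\Pi_{\alpha,\ell}(b)\ne0$ for every
$\alpha$. By Lemma~\ref{lem:frob}, all but $Cp^\ell$ points are good.

\begin{Lem}\label{lem:good}
The Newton polygon of $H$ at a good point is the generic one.
\end{Lem}

\begin{proof}
\emph{Step 1: the slopes of $\fg_j$.} The maps $\varphi_\alpha$ define a
semilinear endomorphism of the $\ell$-dimensional space
$\bigoplus V_\alpha(b)$. The kernels of its powers stabilize after $\ell$
steps. So at a good point $\Pi_{\alpha,a}(b)\ne0$ for all $a$.

Let $a$ be so divisible that $\Phi^a$ preserves every $\fg_j$, and preserves
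every isotypic component of $H$ and of the $\bigwedge^r\fg_j$. By Schur's
lemma, $\Phi^a$ acts on $\bigwedge^r\fg_j$ as a direct sum of maps
$\varphi_{\alpha,a}\otimes A_{\alpha,a}$. Here $\varphi_{\alpha,a}$ is the
$a$-fold composite, and $A_{\alpha,a}$ is a constant matrix. At a good point,
$\varphi_{\alpha,a}$ is integral and nonzero modulo $p$. So
$v(\Phi^a)=\min_\alpha v(A_{\alpha,a})$ does not depend on the point. By
\S\ref{sec:np}, each $\fg_j$ has the same slopes at all good points.

\emph{Step 2: the slopes of $H$.} Let $\nu$ be the endomorphism of the
crystalline fiber $H_b[1/p]$ which acts on each slope subspace as
multiplication by the slope. Then $\ad\nu$ preserves each $\fg_{j,b}$, and
its eigenvalues there are the slopes of $\fg_j$. Since $\fg_b$ is semisimple,
$\nu=\nu'+\nu''$, where $\nu'\in\fg_b$ and $\nu''$ commutes with $\fg_b$.
Also $\tr\nu'\nu''=0$, because $\fg_b=[\fg_b,\fg_b]$. Therefore
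\begin{equation}\label{eq:squares}
 \tr\nu^2=\sum_j c_j\tr\big((\ad\nu)^2|\fg_{j,b}\big)+\tr\nu''^2 .
\end{equation}
Here $c_j$ is the ratio of the trace form of $H$ to the Killing form on
$\fg_j$, which does not depend on $b$.

We claim that the last term does not depend on $b$ either. On an isotypic
component $E\otimes N$ of $H$, with $E$ irreducible, we have
$\Phi^a=\varphi\otimes A$ with $A$ constant. By Schur's lemma, and because
$\nu'$ is traceless on $E$, the operator $\nu''$ acts there as the slope
operator of $A$ plus the average slope of $\varphi$. The connection $\det E$
is trivial, since $G$ is connected and semisimple. So $\det\varphi$ is
constant, and the claim follows.

Thus $\tr\nu^2$ has the same value at all good points. The good points form a
cofinite set, so one of them has the generic polygon. By \S\ref{sec:np}, all
of them do.
\end{proof}

\subsection{Counting jumps}\label{sec:jumps}

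\begin{proof}[Proof of Proposition~\ref{prop:curve}]
The image of $B^\circ$ omits at most $C$ values of $t$. So (1) follows from
Lemma~\ref{lem:good}.

Let $u\in\Lambda(\F_p)$. For (2) we must count the points $b\in B^\circ(k)$
with $t(b)\in\F_p$ which are not good. Such a point lies over an
$\F_p$-point of the quotient $B^\circ/\Gamma$, and so has a Frobenius element
$\gamma\in\Gamma$. This element preserves $\fm$, and it satisfies
$\phi(b)^p=(\gamma^*\phi)(b)$ for all regular functions $\phi$ on
$B^\circ\otimes R/\fm$. Fix $\gamma$ and $\alpha$, and put
\[
 X_j=(\gamma^j)^*M_{\tau^{\ell-1-j}\alpha},\qquad
 E_j=(\gamma^j)^*V_{\tau^{\ell-j}\alpha}\qquad(0\le j<\ell).
\]
At the points with Frobenius element $\gamma$,
\[
 \Pi_{\alpha,\ell}(b)=X_0(b)X_1(b)\cdots X_{\ell-1}(b).
\]
The left side involves functions of degree up to $Cp^\ell$, while each $X_j$
has degree at most $Cp$.

As $\gamma$ fixes $t$, the columns of $X_j$ are horizontal sections of $E_j$.
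Together they form a horizontal section of a direct sum $E$ of copies of the
$E_j$. Only finitely many bundles $E$ arise as $p$ and $u$ vary. Apply
Proposition~\ref{prop:generic} to each entry of the matrix product. At all
but $Cp^{1-\eta}$ of the points under consideration where
$\Pi_{\alpha,\ell}$ vanishes, all iterated derivatives of the product along
$\fa_b$ vanish.

On the other hand, suppose that $\fa$ acts trivially on $E_j$. Then $E_j$ has
zero $p$-curvature, and hence so does $V_{\tau^{\ell-j}\alpha}$. By
Lemma~\ref{lem:frob}(3), $\det X_j\not\equiv0$. By
Lemma~\ref{lem:frob}(1), the matrices $X_j(b)$ therefore satisfy the
hypotheses of Lemma~\ref{lem:unif}(3) at all but $C$ points. At these points
some iterated derivative is nonzero. Summing over $\gamma$ and $\alpha$
proves (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:newton}}

For a fixed $p$, the exceptional locus is a nowhere dense closed set, and has
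$O(q^{m-1})$ points over $\F_q$. So we may discard finitely many primes. We
may also remove a nowhere dense closed subset of $S$.

We can thus assume that $S$ is finite \'etale over an open set
$U\subset\A^m_\Z$. View $\cX$ as a family over $U$. The slopes at a point of
$U$ are the union of the slopes at the geometric points above it. By the sum
of squares criterion, every exceptional point of $S$ lies over an exceptional
point of $U$. So we may assume $S=U$. For large $p$ the relative crystalline
cohomology is an $F$-crystal. By purity, the exceptional locus
$Z\subset U_{\bar\F_p}$ is empty or a hypersurface.

\emph{Large extensions.} Apply Proposition~\ref{prop:curve}(1) with $e=1$,
and let $\ell$ be the integer it provides. We may assume $\ell\ge1$. A
general line meets $Z$ in $\deg\bar Z$ distinct points, all of which are
jumps. Hence $\deg\bar Z\le Cp^\ell$, and
\begin{equation}\label{eq:SZ}
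 \#\bar Z(\F_q)\le Cp^\ell q^{m-1}.
\end{equation}
For $q=p^f$ with $f>\ell$, this is at most $Cq^{m-1/(\ell+1)}$.

\emph{Prime fields.} Now apply Proposition~\ref{prop:curve}(2) with $e=\ell$.
Choose a curve $u$ over $\F_p$ of degree at most $\ell$ and an element
$t\in\F_p$, uniformly and independently. Then $u(t)$ is uniformly distributed
in $\F_p^m$. The probability that $u\notin\Lambda(\F_p)$ is $O(1/p)$.

Let $\zeta$ generate $\F_{p^{\ell+1}}$ over $\F_p$. Then $u(\zeta)$ is
uniformly distributed in $\F_{p^{\ell+1}}^m$. By \eqref{eq:SZ}, the
probability that $u(\A^1)\subset\bar Z$ is also $O(1/p)$. For the remaining
curves, $u^*\cX$ has the same generic polygon as $\cX$. So $u(t)\in Z$ only
if $t$ is a jump. Therefore $\#Z(\F_p)/p^m=O(p^{-\eta})$, where we take
$\eta\le1$.

\emph{Extensions of degree $2\le f\le\ell$.} Let $U_f\subset\A_\Z^{f+fm}$
parametrize the pairs $(P,u)$ such that $P$ is a monic separable polynomial
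of degree $f$, and $u$ is a curve of degree less than $f$ mapping the roots
of $P$ into $U$. Let $\cX_f\to U_f$ be the smooth projective family whose
geometric fiber is the disjoint union of the $\cX_{u(\zeta)}$ over the roots
$\zeta$ of $P$. Its generic slopes are those of $\cX$, repeated $f$ times.

For each irreducible $P$ over $\F_p$, evaluation at a root identifies the
points $(P,u)\in U_f(\F_p)$ with $U(\F_{p^f})$. This identification respects
exceptional points. There are at least $p^f/2f$ such polynomials. The prime
field case for $\cX_f$ gives
\[
 \frac{p^f}{2f}\,\#Z(\F_{p^f})\le Cp^{f+fm-\eta_f}
\]
for some $\eta_f>0$. Only finitely many values of $f$ occur, so the theorem
follows. \qed

\section{Uniformity in the prime}\label{sec:unif}

We first prove the characteristic zero form of Lemma~\ref{lem:unif}(3). It
uses the familiar degeneration of a group element to a projection of rank
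one.

\begin{Lem}\label{lem:product}
Let $G'$ be a connected semisimple complex group. Let
$\rho_0,\dots,\rho_{\ell-1}$ be representations of $G'$ on $\C^r$, each
irreducible or trivial. Let $M_j$ be nonzero $r\times r$ matrices, with $M_j$
invertible whenever $\rho_j$ is trivial. Then for some $g\in G'$,
\[
 \rho_0(g)M_0\,\rho_1(g)M_1\cdots\rho_{\ell-1}(g)M_{\ell-1}\ne0 .
\]
\end{Lem}

\begin{proof}
Let $\pi_1,\dots,\pi_a$ be the nontrivial $\rho_j$, in order. If there are
none, the claim is clear. Otherwise the product has the form
$N_0\,\pi_1(g)N_1\cdots\pi_a(g)N_a$, where $N_0$ is invertible. Each other
$N_j$ is a nonzero matrix times invertible ones, and so is nonzero.

Take $g=h\lambda(x)h'$, where $\lambda$ is a regular dominant cocharacter.
The top coefficient in $x$ of $\pi_j(g)$ is the rank one matrix
$(hv_j)(w_jh')$. Here $v_j$ is a highest weight vector and $w_j$ is the dual
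row vector. The corresponding coefficient of the product is
\[
 (N_0hv_1)\cdot\prod_{j<a}\big(w_jh'N_jhv_{j+1}\big)\cdot(w_ah'N_a).
\]
By irreducibility, the vectors $hv_j$ span $\C^r$, and the row vectors
$w_jh'$ span its dual. So none of the factors vanishes identically on
$G'\times G'$. This variety is irreducible, so all the factors are nonzero at
some point.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unif}]
By Chevalley's theorem, a constructible subset of a finite type $R$-scheme
with empty generic fiber becomes empty after $\Lambda$ is shrunk.

Statement (1) says that a map of vector bundles has constant rank and a given
kernel. This holds on the generic fiber, and so spreads out.

For the first part of (2), embed each bundle over $R$, and in every fiber, in
a sum of copies of a fixed line bundle. For the second part, the horizontal
subbundles of degree zero form a constructible subset of a Quot scheme of
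finite type over $R$. On the geometric generic fiber they correspond to
subrepresentations of $G$. Now $V_\alpha$ is irreducible, and the $\fg_j$ are
irreducible and pairwise non-isomorphic. So the subbundles not listed in (2)
form a constructible set with empty generic fiber.

In (3) there are finitely many choices of $\fa$ and of the $E_j$. The entries
of the product and their derivatives lie in a space of polynomials of bounded
dimension. So it is enough to consider derivatives of bounded order, and the
set of $(b,M_0,\dots,M_{\ell-1})$ violating (3) is constructible. On the
generic fiber, embed $K_1$ in $\C$. Apply Lemma~\ref{lem:product} to the
simply connected group with Lie algebra $\fa_b$, which acts on each $E_j$
irreducibly or trivially. The product is then a nonzero analytic function on
a connected group. One of its iterated derivatives at the identity is
therefore nonzero, and the violating set has empty generic fiber.
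\end{proof}

\end{document}
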